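\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\varsigma}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}\\}

\title[Derivation of the Burton--Cabrera--Frank law]{Derivation of the Burton--Cabrera--Frank law\\ from a phase field model of spiral growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a phase field model for a crystal face growing around screw dislocations. It is a semilinear heat equation in a perforated plane, with a periodic potential and a multivalued phase. For a small supersaturation $\sigma$, we prove that the growth rate is asymptotically proportional to $|N|\sigma^2$, where $N$ is the total Burgers number. This is the parabolic law of Burton, Cabrera and Frank. We obtain the exact constant, which does not depend on the size, shape or arrangement of the dislocation cores, and its correction for a finite crystal. The proof adapts the hull function method by which Monneau and Patrizi derived Orowan's law.
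\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

A screw dislocation ending on the face of a crystal creates a step that growth cannot remove. In a supersaturated medium this step winds into a rotating spiral, and the face rises by one layer at each turn.

We describe the dislocation cores by finitely many bounded, smooth, simply connected open sets $O_j\subset\R^2$ with disjoint closures. We fix points $x_j\in O_j$ and Burgers numbers $N_j\in\Z$, and set
$$\vartheta(x)=\frac1{2\pi}\sum_jN_j\arg(x-x_j),\qquad N=\sum_jN_j,\qquad \Omega_L=B_L\setminus\bigcup_j\overline{O_j}.$$
Here $B_L$ is the disc of radius $L$ centered at the origin, with $L$ large, and $B_\infty=\R^2$. The height $u$ of the face solves
\begin{equation}\label{model}
\begin{cases}
\p_tu=\Delta u-W'(u+\vartheta)+\sigma&\text{in }(0,\infty)\times\Omega_L\\
\p_\nu u=0&\text{on }(0,\infty)\times\p\Omega_L\\
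u(0,\cdot)=u_0&\text{on }\Omega_L,
\end{cases}
\end{equation}
where $u_0$ is bounded and continuous, $\nu$ is the outer normal and $\sigma>0$ is the supersaturation. The potential $W$ is $1$-periodic, so the equation does not depend on the branch of $\vartheta$. Ogiwara and Nakamura \cite{ON} studied this model, which they attribute to Kobayashi. Karma and Plapp \cite{KP} simulated a version coupled with surface diffusion.

Problem \eqref{model} has a unique solution that is bounded on bounded time intervals. It satisfies the comparison principle and is invariant under $u\mapsto u+1$. Hence the lower and upper \emph{growth rates}
$$R^-(\sigma,L)=\inf_x\liminf_{t\to\infty}\frac{u(t,x)}t,\qquad R^+(\sigma,L)=\sup_x\limsup_{t\to\infty}\frac{u(t,x)}t$$
do not depend on $u_0$. In a bounded annulus, it is proved in \cite{ON} that there is a unique and stable spiral wave that rotates and rises at constant speed. In that case both rates equal this speed.

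The theory of Burton, Cabrera and Frank \cite{BCF} predicts that, in a large crystal and for small $\sigma$,
\begin{equation}\label{bcf}
R^\pm\simeq \mathrm{const}\cdot|N|\,\sigma^2 .
\end{equation}
It treats steps as curves whose normal velocity is a constant minus their curvature. In suitable units, a rigidly rotating curve attached to the origin is then described by
\begin{equation}\label{ode}
\mu'=y\left(1-\omega\sqrt{y^2-\mu^2}\right),\qquad\mu(0)=0 .
\end{equation}
Here $\omega$ is the angular velocity, $y$ is the radius, and $\mu/y$ is the sine of the angle between the curve and the radial direction. The next statement is known in substance, see \cite{IIY,FIM}. We prove it in the appendix.

\begin{prop}[The Burton--Cabrera--Frank spiral]\label{spiral}
For $\omega>0$, problem \eqref{ode} has a unique solution $\mu_\omega$ with $0<\mu_\omega<y$ on a maximal interval $(0,y_\omega)$, and $\mu_\omega$ is analytic at $0$. If $y_\omega<\infty$, then either $\mu_\omega(y_\omega)=0$ and $\mu_\omega'(y_\omega)<0$, or $\mu_\omega(y_\omega)=y_\omega\ge2$. For $\Lambda\in(0,\infty]$, the number
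$$\omega(\Lambda)=\inf\{\omega>0:\ y_\omega<\infty,\ y_\omega\le\Lambda,\ \mu_\omega(y_\omega)=0\}$$
is positive and finite. Moreover $\omega_*=\omega(\infty)$ is the only $\omega$ for which $y_\omega=\infty$.
\end{prop}

Numerically $\omega_*\approx0.331$. The value $2\pi/\omega_*\approx19$ is the distance between successive turns, in units of the critical radius, found by Cabrera and Levine \cite{CL}. Our aim is to derive \eqref{bcf}, with this constant, from \eqref{model}.

\subsection{Main result}

We assume that
\begin{equation}\label{W}
\begin{cases}
W\in C^3(\R),\quad W(v+1)=W(v)\text{ for all }v,\\
W=0\text{ on }\Z,\quad W>0\text{ on }\R\setminus\Z,\\
\alpha=W''(0)>0.
\end{cases}
\end{equation}
The profile of a single step is the solution $\phi$ of
$$\phi'=\sqrt{2W(\phi)},\qquad\phi(0)=\tfrac12 .$$
It increases from $0$ to $1$ and satisfies $\phi''=W'(\phi)$. We put
$$\gamma=\int_\R(\phi')^2,\qquad c_0=\frac1\gamma .$$

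\begin{thm}[Burton--Cabrera--Frank law]\label{main}
Assume \eqref{W}. Let $L=L(\sigma)\in(0,\infty]$ satisfy $c_0\sigma L\to\Lambda\in(0,\infty]$ as $\sigma\to0^+$. Then
\begin{equation}\label{law}
\frac{R^\pm(\sigma,L)}{\sigma^2}\longrightarrow\frac{|N|}{2\pi}\,\omega(\Lambda)\,c_0^2\qquad\text{as }\sigma\to0^+ .
\end{equation}
If $N=0$, then $R^\pm(\sigma,L)=0$ for all small $\sigma$.
\end{thm}

For the infinite crystal the limit is $|N|\omega_*c_0^2/(2\pi)$. The cores enter only through $N$. This confirms, for \eqref{model}, two further predictions of \cite{BCF}: a tight group of dislocations is $|N|$ times as active as a single one, and a tight group with $N=0$ is inactive.

We know of no earlier rigorous derivation of \eqref{bcf} from a phase field equation, even for one circular core. The closest work is \cite{ON}, which does not give the asymptotics of the speed. Much more is known when the motion by curvature is postulated. Forcadel, Imbert and Monneau \cite{FIM} treat the steady spiral and the long time behavior, and Li and Scheel \cite{LS} treat spirals anchored on a circle. Growth rates in the level set model are studied by Ohtsuka, Tsai and Giga \cite{OTG} and by Mitake and Tran \cite{MT}. The passage from phase fields to moving curves is classical \cite{C,BSS}, and was considered for multiple wells in \cite{J,O}. These singular limits concern bounded intervals of the rescaled time, and do not cover a step ending at a core whose size is comparable to the width of the step. In Theorem \ref{main} the cores are fixed, and $t\to\infty$ is taken before $\sigma\to0$.

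Our method comes from the derivation of Orowan's law by Monneau and Patrizi \cite{MP}. They superpose widely spaced layers and their correctors into an approximate hull function, and read off the effective velocity from the comparison principle. We do the same along a spiral, with a spacing that depends on the radius. Slowly modulated periodic profiles go back at least to \cite{HK}, and are used for multiple-well equations in \cite{J}. The main new ingredient is the barrier of Lemma \ref{core}, which screens an arbitrary group of cores.

We do not claim a rate of convergence in \eqref{law}, nor that $R^-(\sigma,\infty)=R^+(\sigma,\infty)$ for fixed $\sigma$.

\subsection{Organization of the article}

Section \ref{s2} explains the strategy, defines the ansatz and deduces Theorem \ref{main} from Proposition \ref{good}. Section \ref{s3} states two preliminary lemmata and expands the equation on the ansatz. Section \ref{s4} constructs the barrier around the cores and proves Proposition \ref{good}. The appendix (Section \ref{s5}) contains the proofs of Proposition \ref{spiral} and of the two lemmata.

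\section{Ideas and proof of the growth law (Theorem \ref{main})}\label{s2}

A reflection of the plane changes $N$ into $-N$, so we assume $N\ge0$. We write
$$n=\frac N{2\pi},\qquad\ep=c_0\sigma,$$
and use polar coordinates $(r,\theta)$. We fix $r_0\ge1$ such that all the cores lie in $B_{r_0/2}$. For $r\ge r_0$ we have $\vartheta=n\theta+\vartheta_0$, where $\vartheta_0$ is single valued and bounded, and $|\nabla\vartheta_0|\le Cr^{-2}$. Since $\vartheta$ is harmonic, the equation for $U=u+\vartheta$ is $\NL[U]=0$, where
$$\NL[U]=\p_tU-\Delta U+W'(U)-\sigma .$$

\subsection{Heuristic for the proof}

This subsection is formal. Let $m$ and $\ell>0$ be functions of $r$ with
\begin{equation}\label{constraint}
m^2+n^2\ell^2=r^2 .
\end{equation}
Given a number $R\ge 0$, consider the phase
\begin{equation}\label{phase}
\xi=n\theta+Rt-\Theta(r),\qquad\Theta'=\frac m{r\ell}.
\end{equation}
We think of the curves $\{\xi\in\Z\}$ as the steps. Since $|\nabla\xi|=1/\ell$, their spacing is $\ell$. Their normal velocity is $R\ell$ and their curvature is $m'/r$. A straight step moves at speed $\ep$ to leading order, so we expect
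\begin{equation}\label{kappa}
\kappa:=R\ell+\frac{m'}r
\end{equation}
to equal $\ep$. For $R=n\omega\ep^2$ and $m=\mu(\ep r)/\ep$, this is equation \eqref{ode}. The Neumann condition asks for $m(L)=0$, which selects $\omega=\omega(\Lambda)$. As in Orowan's law, the rate $R$ is a density times a velocity. The difference is that the density, of order $\ep$, is now chosen by the equation.

This picture fails near the cores. There $n\ell\le r$, so the steps are not far apart, and the domain has no symmetry. We do not try to describe the solution in this region. We instead wind the barrier so tightly that its slope dominates any effect of the cores. We then unwind it slowly, keeping a curvature of the favorable sign. This can be done with $|m|$ of order $\sqrt r$ for large $r$, which is negligible at the scale $r\sim1/\ep$.

\subsection{The ansatz used in the proofs}

For $E>0$ let
$$Q(v)=\sqrt{2W(v)+2E},\qquad\ell(E)=\int_0^1\frac{dv}{Q(v)} .$$
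The map $E\mapsto\ell(E)$ is a decreasing bijection of $(0,\infty)$, with inverse $E(\ell)$. For $E=E(\ell)$, let $\phi_\ell$ solve $\phi_\ell'=Q(\phi_\ell)$ with $\phi_\ell(0)=\frac12$. The \emph{hull function} of spacing $\ell$ is
$$H(\xi,\ell)=\phi_\ell(\ell\xi).$$
With the notation $D_1=\ell^{-1}\p_\xi$, $D_2=\ell\p_\ell$ and $P=D_1H$, it satisfies
\begin{equation}\label{hull}
\begin{gathered}
D_1^2H=W'(H),\qquad H(\xi+1,\ell)=H(\xi,\ell)+1,\\
|H-\xi|\le\tfrac32,\qquad P\ge\sqrt{2E(\ell)}>0 .
\end{gathered}
\end{equation}
For large $\ell$ it is a superposition of translates of $\phi$, see Lemma \ref{layers}.

We use two correctors, which solve
\begin{equation}\label{correctors}
\begin{cases}
\psi''-W''(\phi)\psi=\phi'/\gamma-1,\qquad\psi(\pm\infty)=1/\alpha,\\
\zeta''-W''(\phi)\zeta=\phi'+2z\phi''.
\end{cases}
\end{equation}
The first is the local analogue of the corrector in \cite{GM,MP}, and is given by \eqref{psi} below. The second is $\zeta(z)=z^2\phi'(z)/2$, and compensates for the variation of the spacing. Their superpositions are
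$$\Psi(\xi,\ell)=\frac1\alpha+\sum_{i\in\Z}\Big[\psi(\ell(\xi-i))-\frac1\alpha\Big],\qquad Z(\xi,\ell)=\sum_{i\in\Z}\zeta(\ell(\xi-i)).$$

A \emph{profile} is a triple $(m,\ell,a)$ of smooth functions of $r$ satisfying $\ell>0$ and \eqref{constraint}. To a profile, a number $R$ and a phase \eqref{phase}, we associate the ansatz
\begin{equation}\label{ansatz}
U=H(\xi,\ell)+a\,\Psi(\xi,\ell)+b\,Z(\xi,\ell),\qquad q=\frac{\ell'}\ell,\quad b=\frac{qm}r .
\end{equation}
The function $U-\vartheta$ is single valued for $r\ge r_0$. In what follows, the sign $\sg=1$ corresponds to supersolutions and $\sg=-1$ to subsolutions.

\begin{prop}[Good ansatz]\label{good}
Let the assumptions of Theorem \ref{main} hold. Fix $\sg\in\{-1,1\}$, $\omega>0$ with $\sg(\omega-\omega(\Lambda))>0$, and $\ell_0>0$ with $n\ell_0\le\frac12$. Set $R=n\omega\ep^2$. There are $\eta,C>0$ such that, for all small $\sigma$, some ansatz \eqref{ansatz} defined for $r_0\le r\le L$ has the following properties:
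\begin{itemize}
\item[(i)] $\sg\NL[U]\ge\eta\sigma/2$;
\item[(ii)] $|U-\xi|\le2$ and $\sg\Theta'\ge1/(2\ell_0)$ for $r_0\le r\le r_0+1$;
\item[(iii)] if $L<\infty$, then $\sg\p_rU\ge-C\sigma^2$ for $r=L$;
\item[(iv)] $U-\xi$ is bounded and $\sg\Theta$ is bounded from above.
\end{itemize}
\end{prop}

\subsection{Proof of Theorem \ref{main}}

Fix $\sg$ and $\omega$ as in Proposition \ref{good}. Let $h$ be the solution of $-\Delta h=\max|W'|+1$ in $\Omega_{r_0+1}$, with $\p_\nu h=0$ on the cores and $h=0$ for $r=r_0+1$. Put
$$A=3+\sup|\vartheta_0|+\sup|h|,$$
and choose $\ell_0$ with $n\ell_0\le\frac12$ and $1/(2\ell_0)>2A+1$. For small $\sigma$, let $U$ be given by Proposition \ref{good}.

For $r\ge r_0$ we set
$$w=U-\vartheta+\sg C_1\sigma^2e^{r-L},$$
where the last term is omitted if $L=\infty$. If $L<\infty$, then $|\nabla\vartheta_0|\le CL^{-2}\le C\sigma^2$ for $r=L$. By (iii), we can thus fix $C_1$, independent of $\sigma$, so that $\sg\p_\nu w\ge0$ there. The added term changes $\NL$ by $O(\sigma^2)$. By (i), for small $\sigma$, the function $w$ is a supersolution of \eqref{model} in $\{r\ge r_0\}$ if $\sg=1$, and a subsolution if $\sg=-1$.

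When $R+\sigma\le1$, the same is true in $\Omega_{r_0+1}$, including the condition on the cores, for
$$v=Rt-\Theta(r_0)+\sg(h-A-1).$$
By (ii), for $r_0\le r\le r_0+1$ and small $\sigma$,
$$\big|\sg(w-v)+\sg(\Theta(r)-\Theta(r_0))-A-1\big|\le A .$$
Hence $\sg w>\sg v$ for $r=r_0$, and $\sg w<\sg v$ for $r=r_0+1$. We define $\hat u$ by
$$\sg\hat u=\begin{cases}\sg v&\text{for }r\le r_0,\\ \min(\sg v,\sg w)&\text{for }r_0\le r\le r_0+1,\\ \sg w&\text{for }r\ge r_0+1.\end{cases}$$
This is a viscosity supersolution of the equation and boundary condition in \eqref{model} if $\sg=1$, and a subsolution if $\sg=-1$.

By (iv), $\sg\hat u$ is bounded from below on bounded time intervals. So $\sg u_0\le\sg\hat u(0,\cdot)+j$ for some integer $j$, and the comparison principle gives $\sg u\le\sg\hat u+j$ for all times. For fixed $x$, the function $\hat u(t,x)-Rt$ is bounded. Therefore, for all small $\sigma$,
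$$R^+\le n\omega\ep^2\quad\text{if }\omega>\omega(\Lambda),\qquad R^-\ge n\omega\ep^2\quad\text{if }0<\omega<\omega(\Lambda).$$
Since $R^-\le R^+$, this proves \eqref{law}. When $n=0$ it gives $R^\pm=0$. \qed

\section{Preliminary asymptotics}\label{s3}

The goal of this section is Lemma \ref{first}, which computes $\NL[U]$ for a general profile. We write $f\asymp g$ when $f/g$ lies between two positive constants.

\subsection{Preliminary results}

The following two lemmata are proved in the appendix. We set $\mathcal L=D_1^2-W''(H)$.

\begin{lem}[Superposition of layers]\label{layers}
Let $\ell_0>0$. There are $C,c>0$, depending only on $W$ and $\ell_0$, such that the following holds for $\ell\ge\ell_0$ and $\xi\in\R$. With $z_i=\ell(\xi-i)$,
\begin{gather}
\Big|H-\sum_{i\ge0}\phi(z_i)-\sum_{i<0}(\phi(z_i)-1)\Big|+\Big|P-\sum_{i\in\Z}\phi'(z_i)\Big|\le Ce^{-c\ell},\label{sum}\\
\big|\mathcal L\Psi-(P/\gamma-1)\big|+\big|\mathcal LZ-(2D_2P+P)\big|\le Ce^{-c\ell},\label{lin}\\
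|D_1\Psi|+|D_1Z|+|D_2H|\le C\sqrt P+Ce^{-c\ell}.\label{sqrtP}
\end{gather}
Moreover $|\Psi|+|Z|\le C$, and for $F\in\{H,\Psi,Z\}$,
\begin{equation}\label{bounded}
|D_1F|+|D_1^2F|+|D_2F|+|D_2D_1F|+|D_2^2F|\le C .
\end{equation}
\end{lem}

\begin{lem}[Outer curves]\label{outer}
Let $\omega>0$ and $\sg(\omega-\omega(\Lambda))>0$. There are $\eta>0$, $\Lambda'\in(0,\Lambda)$, an interval $I$ equal to $[0,\infty)$ or to $[0,Y]$ with $\Lambda<Y<\infty$, and $\mu\in C^\infty(I)$, with the following properties. We have $\mu(0)=\mu'(0)=0$ and $|\mu|<y$ for $y>0$. With $\varrho=\sqrt{y^2-\mu^2}$,
\begin{equation}\label{strict}
\sg\Big(\frac{\mu'}y+\omega\varrho-1\Big)\ge2\eta\quad\text{for }y>0,\qquad\sg\mu<0\quad\text{for }y\ge\Lambda' .
\end{equation}
If $I$ is unbounded, then $\varrho$ is constant for large $y$.
\end{lem}

\subsection{First asymptotics}

Recall that $\kappa$, $q$ and $b$ are defined in \eqref{kappa} and \eqref{ansatz}.

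\begin{lem}[First asymptotics]\label{first}
Suppose that, at a radius $r\ge1$, we have $\ell\ge\ell_0$ and, for some $\delta\in[1/r,2]$,
\begin{equation}\label{size}
|q|+|a|+|\kappa|\le M\delta,\qquad|q'|+|a'|+|a''|+|b'|+|b''|\le M\delta^2 .
\end{equation}
Then, with $C$ depending only on $W$, $\ell_0$ and $M$,
\begin{gather}
\Big|\NL[U]-\Big(\kappa-\frac a\gamma\Big)P-(a-\sigma)\Big|\le C(|a|+|q|)e^{-c\ell}+C\delta^2,\label{expansion}\\
\Big|\p_rU+\frac mrP\Big|\le C\delta\big(\sqrt P+e^{-c\ell}\big)+C\delta^2 .\label{radial}
\end{gather}
If in addition $\ell$ is constant near $r$, then
\begin{equation}\label{constant}
|\NL[U]-\kappa P+\sigma|\le C(|a|+|a'|+|a''|).
\end{equation}
\end{lem}

\begin{proof}
\step{Step 1: exact formulas}
By \eqref{constraint}, the vector $\mathbf e=\ell\nabla\xi=-\frac mr\mathbf e_r+\frac{n\ell}r\mathbf e_\theta$ has length one, and $\operatorname{div}\mathbf e=-m'/r$. For a function $F(\xi,\ell(r))$,
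\begin{equation}\label{grad}
\p_tF=R\ell\,D_1F,\qquad\nabla F=(D_1F)\,\mathbf e+q\,(D_2F)\,\mathbf e_r .
\end{equation}
We take the divergence, and use $D_1D_2=D_2D_1+D_1$ and $q\,\mathbf e\cdot\mathbf e_r=-b$. This gives
\begin{equation}\label{heat}
\begin{split}
(\p_t-\Delta)F={}&-D_1^2F+\kappa D_1F+b\,(2D_2D_1F+D_1F)\\
&-(q'+q/r)D_2F-q^2D_2^2F .
\end{split}
\end{equation}
For a radial function $f$, we also have
\begin{equation}\label{product}
(\p_t-\Delta)(fF)=f(\p_t-\Delta)F-2f'\p_rF-(f''+f'/r)F .
\end{equation}

\step{Step 2: expansion}
We apply these formulas to $H$, $a\Psi$ and $bZ$. Note that $|b|\le|q|$. By \eqref{bounded} and \eqref{size},
\begin{align*}
(\p_t-\Delta)H&=-W'(H)+\kappa P+b(2D_2P+P)+O(\delta^2),\\
(\p_t-\Delta)(a\Psi+bZ)&=-aD_1^2\Psi-bD_1^2Z+O(\delta^2),\\
W'(U)&=W'(H)+W''(H)(a\Psi+bZ)+O(\delta^2).
\end{align*}
Adding these lines, we find
$$\NL[U]=\kappa P-a\mathcal L\Psi+b\,(2D_2P+P-\mathcal LZ)-\sigma+O(\delta^2).$$
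Now \eqref{expansion} follows from \eqref{lin}.

\step{Step 3: the two other estimates}
By \eqref{grad},
$$\p_rU=-\frac mr(P+aD_1\Psi+bD_1Z)+qD_2H+O(\delta^2),$$
so \eqref{radial} follows from \eqref{sqrtP}. If $\ell$ is constant, then $q=b=0$ and $(\p_t-\Delta)H+W'(H)=\kappa P$ exactly. All the other terms of $\NL[U]+\sigma$ are bounded by $C(|a|+|a'|+|a''|)$, which proves \eqref{constant}.
\end{proof}

Formulas \eqref{grad}--\eqref{product} also show that $\NL[U]$ is a function of $(\xi,r)$ which is $1$-periodic in $\xi$. On a compact range of $r$, it depends continuously, in the uniform norm, on $(R,\sigma)$ and on the profile in the $C^3$ topology. We refer to this as the \emph{continuity of the residual}.

\section{Proof of Proposition \ref{good}}\label{s4}

We first construct the part of the profile that screens the cores. It does not depend on $\sigma$.

\begin{lem}[Unwinding]\label{core}
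Let $\ell_0>0$ and $n\ell_0\le\frac12$. There is a profile $(m_c,\ell_c,a_c)$ on $[r_0,\infty)$, with $m_c,a_c>0$, such that:
\begin{itemize}
\item[(a)] for $R=\sigma=0$ and $\sg=\pm1$, the ansatz of the profile $(\sg m_c,\ell_c,\sg a_c)$ satisfies $\sg\NL[U]>0$ everywhere;
\item[(b)] this ansatz satisfies $|U-\xi|<2$ and $\sg\Theta'>1/(2\ell_0)$ for $r\le r_0+1$;
\item[(c)] $a_c\le\gamma m_c'/r$, and each $f\in\{m_c,\ell_c,a_c\}$ satisfies $|r^jf^{(j)}|\le Cf$ for $j\le3$;
\item[(d)] if $n>0$, then $m_c\asymp r^{1/2}$ and $a_c\asymp r^{-3/2}$; if $n=0$, then $m_c=r$, $\ell_c\asymp r^{3/2}$ and $a_c\asymp r^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
\step{Step 1: a family of profiles}
For parameters $\beta,\tau\in[0,1]$ and $k\in(0,1]$, we set
$$g=r^\beta+\tau r^3,\qquad s_0=\frac{n^2\ell_0^2}{r^2-n^2\ell_0^2}\le\frac1{3r^2},\qquad s=s_0g,$$
$$m=\frac r{\sqrt{1+s}},\qquad\ell^2=\ell_0^2\,\frac{g(1+s_0)}{1+s},\qquad a=\frac{km}{r^2}.$$
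Since $n^2\ell_0^2(1+s_0)=r^2s_0$, the constraint \eqref{constraint} holds. Since $g\ge1$, we have $\ell\ge\ell_0$.

The functions $g$, $s_0$, $1+s_0$ and $1+s$ satisfy $|r^jf^{(j)}|\le Cf$ for $j\le3$, uniformly in the parameters. Hence so do $m$, $\ell$ and $a$. For $R=0$, the bounds \eqref{size} therefore hold with $\delta=1/r$ and a constant $M$ independent of $\beta,\tau,k$. Let $C_0$ be the corresponding constant in Lemma \ref{first}.

We have $rs_0'=-2s_0(1+s_0)$ and $0\le rg'\le3g$, so $rs'\le s$. Differentiating, we get
\begin{equation}\label{mq}
m'\ge\frac m{2r},\qquad 0\le rq=\frac{rg'/g+2(s-s_0)}{2(1+s)}\le\frac{rg'}{2g}+\frac s{1+s}.
\end{equation}
Also $s\le r$ and $g/(1+s)\ge\frac12\min(g,3r^2)$. Thus
\begin{equation}\label{lower}
a\ge\frac k2\,r^{-3/2},\qquad\ell\ge\frac{\ell_0}2\,r^{\beta/2}.
\end{equation}
If $\tau>0$ and $k\le\gamma/4$, then (c) and (d) hold. It remains to obtain (a) and (b) for the profiles $(\sg m,\ell,\sg a)$. We choose $k$, a radius $r_1$, $\beta$ and $\tau$, in this order.

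\step{Step 2: choice of $k$}
When $\beta=\tau=0$, we have $\ell=\ell_0$ and $m=\sqrt{r^2-n^2\ell_0^2}$, so $m'\ge1$. By \eqref{hull} and \eqref{constant},
$$\sg\NL[U]\ge\frac{\sqrt{2E(\ell_0)}-Ck}r .$$
Moreover $|U-\xi|\le\frac32+Ck$ and $\sg\Theta'\ge\sqrt3/(2\ell_0)$. So, for small $k$, both (a) and (b) hold when $\beta=\tau=0$.

Choose $\ell_1\ge\ell_0$ with $C_0e^{-c\ell_1}\le\frac14$. We fix $k$ as above, and so small that
$$k\le\frac\gamma4,\qquad 4C_0k\le\sqrt{2E(\ell_1)} .$$
For all $\beta$ and $\tau$, \eqref{mq} then gives $m'/r-a/\gamma\ge a/(4k)$. Where $\ell\le\ell_1$, we have $P\ge\sqrt{2E(\ell_1)}$, and so $(m'/r-a/\gamma)P\ge C_0a$. Where $\ell\ge\ell_1$, we have $C_0ae^{-c\ell}\le a/4$. In both cases \eqref{expansion} yields
\begin{equation}\label{margin}
\sg\NL[U]\ge\frac34a-C_0qe^{-c\ell}-\frac{C_0}{r^2}.
\end{equation}

\step{Step 3: choice of $r_1$ and $\beta$}
Fix $r_1\ge r_0+1$ such that $C_0r^{-2}\le\frac k{16}r^{-3/2}$ for $r\ge r_1$. By \eqref{lower}, the last term in \eqref{margin} is then at most $a/8$ in absolute value for $r\ge r_1$.

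By Step 2 and the continuity of the residual, there is $\beta_0\in(0,1]$ such that (b) holds, and (a) holds on $[r_0,r_1]$, whenever $\beta,\tau\le\beta_0$. We fix $\beta\in(0,\beta_0]$ with $2C_0\beta\le k/16$.

Consider $r\ge r_1$ with $\tau r^3\le\beta$. Then $rg'/g\le4\beta$ and $s\le1/r$. So $a\ge k/(2r)$, and by \eqref{mq},
$$C_0q\le\frac{2C_0\beta}r+\frac{C_0}{r^2}\le\frac a4 .$$
Thus the right-hand side of \eqref{margin} is positive at such $r$.

\step{Step 4: choice of $\tau$}
By \eqref{mq}, $q\le3/r$. By \eqref{lower}, there is therefore $r_2$, independent of $\tau$, such that $C_0qe^{-c\ell}\le a/4$ for $r\ge r_2$. We fix $\tau\in(0,\beta_0]$ with $\tau r_2^3\le\beta$. Every $r\ge r_1$ not covered by Step 3 satisfies $r\ge r_2$, and there \eqref{margin} is positive too. This proves (a).
\end{proof}

\noindent{\bf Proof of Proposition \ref{good}.}
We take $\delta=1/r+\ep$. The constants below do not depend on $\sigma$, nor on the radius $r_*$ chosen in the proof. Steps 1--4 treat the case $n>0$.

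\step{Step 1: definition of the profile}
Let $\mu$, $\varrho$, $\eta$, $\Lambda'$ and $I$ be given by Lemma \ref{outer}. Choose $y_0>0$ such that $2y_0<\Lambda'$ and $|\mu|\le y/4$ on $[0,2y_0]$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,y_0]$ and $\chi=0$ on $[2y_0,\infty)$. With $y=\ep r$, we define
$$m=\sg\chi(y)m_c(r)+\frac{\mu(y)}\ep,\qquad a=\sg\chi(y)a_c(r)+(1+\sg\eta)\sigma,$$
and $\ell=\sqrt{r^2-m^2}/n$. For small $\sigma$, the interval $I$ contains $\ep r$ whenever $r\le L$. Steps 2 and 3 show in particular that $|m|<r$.

\step{Step 2: proof of (i) for large $r$}
Let $r$ be so large that $m_c\le r/4$. If $y\le2y_0$, then $|m|\le r/2$. Also $|m^{(j)}|\le Cr^{1-j}$ for $j\le3$, by Lemma \ref{core} and because $\mu=O(y^2)$. Hence $\ell\asymp r$, $q=O(r^{-1})$, and $q',b',b''=O(r^{-2})$.

If $y\ge2y_0$, then
$$\ell=\frac{\varrho(y)}{n\ep},\qquad q=\ep\,\frac{\varrho'}\varrho,\qquad b=\ep\,\frac{\mu\varrho'}{y\varrho}.$$
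Here $\varrho$ is smooth and positive, and it is eventually constant if $I$ is unbounded. Hence $\ell\asymp1/\ep$, $q=O(\ep)$, and $q',b',b''=O(\ep^2)$.

In both cases $\ell\asymp1/\delta$. Moreover
$$|n\ell-\varrho(y)/\ep|\le\chi m_c\le C\ep^{-1/2},\qquad\ep|\chi'|m_c/r\le C\ep^{3/2}.$$
It follows that
$$\kappa=\sg\chi\frac{m_c'}r+\ep\Big(\frac{\mu'}y+\omega\varrho\Big)+O(\ep^{3/2}).$$
In particular \eqref{size} holds. Since $\sigma/\gamma=\ep$, Lemma \ref{core}(c) and \eqref{strict} give
$$\sg\Big(\kappa-\frac a\gamma\Big)\ge\chi\Big(\frac{m_c'}r-\frac{a_c}\gamma\Big)+\eta\ep-C\ep^{3/2}\ge0$$
for small $\sigma$. As $e^{-c\ell}\le C\delta$, we deduce from \eqref{expansion} that
$$\sg\NL[U]\ge\chi a_c+\eta\sigma-C(r^{-2}+\ep^2).$$
Since $a_c\asymp r^{-3/2}$, we can fix $r_*\ge r_0+1$ so large that the above applies, and $a_c\ge Cr^{-2}$, for $r\ge r_*$. Where $\chi\ne1$, we have $r^{-2}\le\ep^2/y_0^2$. So (i) holds for $r\ge r_*$ and small $\sigma$.

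\step{Step 3: proof of (i) for $r\le r_*$, and of (ii)}
As $\sigma\to0$, we have $R\to0$, and the profile converges to $(\sg m_c,\ell_c,\sg a_c)$ in $C^3([r_0,r_*])$. By Lemma \ref{core}(a) and the continuity of the residual, $\sg\NL[U]$ is bounded from below on this range by a positive constant. This completes (i). In the same way, (ii) follows from Lemma \ref{core}(b).

\step{Step 4: proof of (iii) and (iv)}
For $y\ge\Lambda'$ we have $m/r=\mu/y$, and $-\sg\mu/y\ge c_1>0$ by Lemma \ref{outer}. In particular $\sg\Theta'<0$ there. Since $a$ and $b$ are bounded, this gives (iv). For small $\sigma$ we have $\ep L\ge\Lambda'$. So $\delta\le C\ep$ at $r=L$, and \eqref{radial} gives
$$\sg\p_rU\ge c_1P-C\ep\sqrt P-C\ep^2\ge-C'\ep^2 .$$
This is (iii).

\step{Step 5: the case $n=0$}
Now $R=0$. We take $\eta=1$ and the profile
$$m=\sg r,\qquad\ell=\ell_c,\qquad a=\sg(a_c+2\sigma),$$
which satisfies \eqref{size}. Since $\ell_c\asymp r^{3/2}$, the function $\Theta$ has a finite limit at infinity, and (iv) holds. We normalize $\Theta$ so that $\xi\to\frac12$ as $r\to\infty$. By \eqref{sum}, we then have $P\le Ce^{-c\ell}$ for large $r$, with a smaller $c$. So \eqref{expansion} gives
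$$\sg\NL[U]\ge a_c+\sigma-C(r^{-2}+\sigma^2)\ge\sigma/2$$
for $r\ge r_*$, if $r_*$ is large and $\sigma$ is small. The range $r\le r_*$ and property (ii) are treated as in Step 3. Finally, \eqref{radial} gives $|\p_rU|\le C\delta^2\le C\sigma^2$ at $r=L$, which proves (iii). \qed

\section{Appendix}\label{s5}

\subsection{Proof of Proposition \ref{spiral}}

Any solution satisfies $\mu\le y^2/2$. Writing $\mu=yw$, problem \eqref{ode} becomes
$$w(y)=y\int_0^1t\Big(1-\omega ty\sqrt{1-w(ty)^2}\Big)\,dt .$$
The right-hand side is a contraction on $\{\sup|w|\le\frac12\}$, both for continuous functions on a short interval and for holomorphic functions on a small disc. This gives local existence, uniqueness, analyticity and continuous dependence on $\omega$. It also gives $\mu_\omega=y^2/2-\omega y^3/3+O(y^4)$.

If $y_\omega<\infty$, the solution leaves the region $\{0<\mu<y\}$ through the axis $\mu=0$ or through the diagonal $\mu=y$. On the axis we have $\mu'\le0$. Equality would give $\mu''=-\omega y<0$, and hence $\mu<0$ just before the exit, which is impossible. On the diagonal we have $y\ge2$, because $\mu\le y^2/2$. So $\mu'\ge\frac32$ near the exit point, for all nearby values of $\omega$. Consequently the sets $S_0$ and $S_1$ of those $\omega$ which exit through the axis and through the diagonal are open and disjoint.

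We have $\mu_\omega\ge y^2/2-\omega y^3/3$. For $\omega\le3/16$, this lower bound is positive on $(0,4]$ and at least $4$ at $y=4$. So $(0,3/16]\subset S_1$, and $\omega(\Lambda)>0$. For $y\le1$ we have $\mu_\omega\le y/2$, and hence $\mu_\omega\le y^2/2-\omega y^3/(2\sqrt3)$. So for large $\omega$ we have $\omega\in S_0$ and $y_\omega\le\sqrt3/\omega$. Thus $\omega(\Lambda)<\infty$. The number $\omega_*=\inf S_0$ belongs to neither open set, so $y_{\omega_*}=\infty$.

Suppose finally that $\omega_1<\omega_2$ both give global solutions $\mu_1,\mu_2$. Then $\mu_1>\mu_2$ near $0$. As long as this holds,
$$(\mu_1-\mu_2)'\ge(\omega_2-\omega_1)\,y\sqrt{y^2-\mu_2^2}=\Big(1-\frac{\omega_1}{\omega_2}\Big)(y-\mu_2')>0 .$$
So it holds for all $y>0$, and $y>\mu_1-\mu_2\ge(1-\omega_1/\omega_2)(y^2/2-y)$. This is false for large $y$. \qed

\subsection{Proof of Lemma \ref{layers}}

\mbox{}

\step{Step 1: the layer and its correctors}
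By \eqref{W}, we have $\phi'\asymp e^{-\sqrt\alpha|z|}$ and $\min(\phi,1-\phi)+|\phi''|+|\phi'''|\le C\phi'$. The function $f=\phi'/\gamma-1+W''(\phi)/\alpha$ satisfies $|f|\le C\phi'$ and $\int_\R f\phi'=0$. Hence
\begin{equation}\label{psi}
\psi(z)=\frac1\alpha+\phi'(z)\int_0^z\frac1{\phi'(t)^2}\Big(\int_{-\infty}^tf\phi'\Big)\,dt
\end{equation}
solves the first equation in \eqref{correctors}. The inner integral is $O(\phi'(t)^2)$. So $\psi-1/\alpha$ and $\zeta$, with their first two derivatives, are bounded by $C(1+z^2)\phi'$. The equation for $\zeta$ follows from $\phi'''=W''(\phi)\phi'$.

\step{Step 2: dependence on $E$}
We have $E\le E(\ell_0)$. In this range,
$$Q(v)\asymp\operatorname{dist}(v,\Z)+\sqrt E,\qquad|W'|\le CQ .$$
The integrals of $1/Q$ over $(0,\frac12)$ and over $(\frac12,1)$ are both comparable to $\ln(2+1/E)$. Therefore $\sqrt E\le Ce^{-c\ell}$. Also the interval $J_\ell=\phi_\ell^{-1}([0,1])$, which has length $\ell$, contains $[-c\ell,c\ell]$.

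Let a dot denote $E\p_E$ at fixed $z$. Then
$$-\dot\ell=\int_0^1\frac E{Q^3}\asymp1,\qquad|\ddot\ell|\le C .$$
Fix $z\in J_\ell$, and set $v=\phi_\ell(z)$, $p=\phi_\ell'(z)=Q(v)$ and $G=\int_{1/2}^vEQ^{-3}$. Then $|G|\le CE/p^2$. Differentiating the identity $\int_{1/2}^vQ^{-1}=z$, we obtain
\begin{gather*}
\dot v=pG,\qquad\dot p=\frac{W'(v)\dot v+E}p,\qquad\ddot v=\dot pG+p\dot G,\\
\dot G=G-3\int_{1/2}^v\frac{E^2}{Q^5}+\frac{E\dot v}{p^3}.
\end{gather*}
Since $2E\le Q^2$, these formulas give
$$|\dot v|+|\dot p|+|\ddot v|\le CE/p\le C\sqrt E .$$
As $E$ decreases to $0$, the interval $J_\ell$ increases and $(v,p)\to(\phi(z),\phi'(z))$. We integrate in $E$, and convert dots into derivatives in $\ell$. We find that, on $J_\ell$,
\begin{equation}\label{close}
|\phi_\ell-\phi|+|\phi_\ell'-\phi'|+|\phi_\ell''-\phi''|+|\p_\ell\phi_\ell|+|\p_\ell\phi_\ell'|+|\p_\ell^2\phi_\ell|\le Ce^{-c\ell}.
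\end{equation}
For the third term we used $\phi_\ell''=W'(\phi_\ell)$.

\step{Step 3: conclusion}
All the quantities to be estimated are $1$-periodic in $\xi$, so we may assume $z=\ell\xi\in J_\ell$. In the variables $(z,\ell)$ we have $D_1=\p_z$ and $D_2=z\p_z+\ell\p_\ell$. Since $|z|\le\ell$, \eqref{close} shows that, up to errors $O(e^{-c\ell})$ with a smaller $c$, the functions
$$H,\quad P,\quad D_1^2H,\quad D_2H,\quad D_2P,\quad D_2^2H$$
are equal respectively to
$$\phi,\quad\phi',\quad\phi'',\quad z\phi',\quad z\phi'',\quad z\phi'+z^2\phi''.$$
For $i\ne0$ we have $|z_i|\ge c|i|\ell$. On a function of $z_i$, the operators $D_1$ and $D_2$ act as $\p_{z_i}$ and $z_i\p_{z_i}$. By Step 1, the terms with $i\neq0$ in \eqref{sum}, in $\Psi$ and in $Z$ therefore contribute $O(e^{-c\ell})$, together with the derivatives that we need.

This proves \eqref{sum}, \eqref{bounded} and the bound on $|\Psi|+|Z|$. Estimate \eqref{lin} follows from \eqref{correctors}. Estimate \eqref{sqrtP} follows from $(1+z^2)\phi'\le C\sqrt{\phi'}$. \qed

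\subsection{Proof of Lemma \ref{outer}}

For $\omega'>0$, let $f=\sqrt{\omega/\omega'}$. The function $\tilde\mu(y)=\mu_{\omega'}(fy)/f$ satisfies
$$\frac{\tilde\mu'}y+\omega\tilde\varrho=f,\qquad\tilde\varrho=\sqrt{y^2-\tilde\mu^2}.$$
We shall choose $\omega'$ so that $\sg(f-1)>0$. We then construct a continuous, piecewise smooth $\mu$, equal to $\tilde\mu$ near $0$, with $\sg(\mu'/y+\omega\varrho-f)\ge0$. This inequality is linear in $\mu'$. So mollifying near the corners preserves it up to an arbitrarily small error, and gives \eqref{strict} with $\eta=|f-1|/3$.

\step{Case $\sg=1$}
By the definition of $\omega(\Lambda)$, there is $\omega'<\omega$ such that $\mu_{\omega'}$ exits through the axis at $y_{\omega'}\le\Lambda$. Then $f>1$, and $\tilde\mu$ crosses zero with negative slope at a point smaller than $\Lambda$. We continue it as a solution of its equation up to some $y_1<\Lambda$, where $\tilde\mu(y_1)=-\mu_1<0$ and $\tilde\mu'(y_1)<0$. In particular $\omega\tilde\varrho(y_1)>f$.

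On $[y_1,y_2]$ we set $\mu=-\mu_1$. There $\mu'=0$ and $\omega\varrho>f$. For $y\ge y_2$ we set $\mu=-\sqrt{y^2-d^2}$, with $d^2=y_2^2-\mu_1^2$. There
$$\frac{\mu'}y+\omega\varrho=\omega d-\frac1{|\mu|}\ge\omega d-\frac1{\mu_1}\ge f,$$
provided $y_2$ is large. We take $I=[0,\infty)$ and $\Lambda'=y_1$.

\step{Case $\sg=-1$}
Choose $\omega'\in(\omega,\omega(\Lambda))$ with $\omega'\ne\omega_*$. Then $f<1$ and $y_{\omega'}<\infty$. If $\mu_{\omega'}$ exits through the axis, then $y_{\omega'}>\Lambda$. In this case we take $\mu=\tilde\mu$ on $I=[0,Y]$, with $\Lambda<Y<y_{\omega'}/f$.

Otherwise $\tilde\mu$ reaches the diagonal at a point $\bar y\ge2/f$. We follow $\tilde\mu$ up to some $y_1<\bar y$. For $y\ge y_1$ we set $\mu=\sqrt{y^2-d^2}$, with $d=\tilde\varrho(y_1)$. There
$$\frac{\mu'}y+\omega\varrho=\frac1\mu+\omega d\le\frac1{\tilde\mu(y_1)}+\omega d .$$
As $y_1\to\bar y$, the right-hand side tends to $1/\bar y\le f/2$. So it is at most $f$ when $y_1$ is close to $\bar y$, and we take $I=[0,\infty)$.

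In both situations $\mu>0$ for $y>0$, and any $\Lambda'\in(0,\Lambda)$ is admissible. \qed

\end{document}
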